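\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\B}{\mathcal B}
\newcommand{\PP}{\mathcal P}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tor}{\operatorname{Tor}}

\begin{document}

\title{The homology of instanton moduli spaces on K\"ahler surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the homological Atiyah--Jones conjecture for $SU(2)$-instantons on every compact K\"ahler surface, algebraic or not. The passage beyond the algebraic category rests on an exact statement, valid for all ranks and charges: on a K\"ahler surface which is minimal or has positive algebraic dimension, every instanton moduli space is homeomorphic to an instanton moduli space on a projective surface.
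\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(X,\omega)$ be a compact K\"ahler surface, which we do not assume to be algebraic, and consider the $SU(r)$-bundle on $X$ with $c_2=k$. Denote by $\B^*_{r,k}$ the space of irreducible connections on it modulo gauge. Let $M_{r,k}(X,\omega)\subset\B^*_{r,k}$ be the moduli space of instantons, i.e.\ of solutions to the Hermitian--Yang--Mills equations
\[
F_A^{0,2}=0,\qquad \Lambda_\omega F_A=0 .
\]
We omit $r$ when $r=2$. The homotopy type of $\B^*_{r,k}$ is determined by topological data, while $M_{r,k}$ depends on the complex structure and on the K\"ahler class. Atiyah and Jones \cite{AJ} predicted, originally for $S^4$, that in low degrees the difference disappears as $k$ grows.

Our first main result proves the homological form of this prediction.

\begin{theorem}\label{thm-main}
Let $(X,\omega)$ be a compact K\"ahler surface. There are constants $\delta,C>0$ such that the inclusion induces isomorphisms
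\[
H_i\big(M_k(X,\omega);\Z\big)\xrightarrow{\ \sim\ }H_i(\B^*_k;\Z)\qquad\text{for } i\le\delta\sqrt k-C .
\]
If $X$ is minimal or has a non-constant meromorphic function, the same holds for $i\le\delta k-C$.
\end{theorem}

In particular $M_k$ is non-empty and connected for large $k$. If $X$ is simply connected, its rational cohomology in this range is the polynomial algebra on Donaldson's $\mu$-classes \cite[Chapter 5]{DK}. No genericity of $\omega$ is needed.

Taubes \cite{Tau} proved a stable version of the conjecture, in which one is allowed to add instantons. The conjecture itself was proved for $S^4$ by Boyer, Hurtubise, Mann and Milgram \cite{BHMM}, for ruled surfaces by Hurtubise and Milgram \cite{HM}, and for rational surfaces by Gasparim \cite{Gas}; see \cite{BGR} for a discussion of the remaining cases. On a general projective surface, Gieseker--Li \cite{GL} and O'Grady \cite{OG} proved irreducibility for large $k$, and Li \cite{Li} computed the first two Betti numbers.

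\

These results on complex surfaces all use ample line bundles. On a non-algebraic surface a general stable bundle has no subsheaf of smaller positive rank, and no twist of it has a section. Basic properties of the moduli spaces in this generality are recent. Zhou \cite{Zhou} showed that Uhlenbeck limits on any compact K\"ahler surface are limits of sheaves in flat families, and deduced that semistable sheaves with fixed topology are bounded. Our second main result identifies the moduli spaces themselves, in every rank and charge.

\begin{theorem}\label{thm-homeo}
Suppose that $X$ is minimal or has a non-constant meromorphic function. Then the smooth manifold underlying $X$ carries a projective complex structure $Y$ with the following property. For all $r$ and $k$ there are a K\"ahler class $\omega'$ on $Y$ and a homeomorphism
\[
M_{r,k}(X,\omega)\xrightarrow{\ \sim\ }M_{r,k}(Y,\omega')
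\]
which commutes up to homotopy with the inclusions into $\B^*_{r,k}$.
\end{theorem}

For K3 surfaces and tori this is the familiar hyperk\"ahler rotation. The new case is that of non-algebraic elliptic surfaces, where multiple, reducible and non-minimal fibres are all allowed.

\

We now describe the proof. An elliptic K\"ahler surface can be made projective by twisting with fibre translations, as in Kodaira's work \cite{Kod}. A bundle can follow the twist if it has a holomorphic connection along the fibres where the twist takes place. No single choice of these fibres, or of the connection, works for all bundles. However, the choices that work depend only on the spectral curve of the bundle (cf.\ \cite{FMW}), and twisting does not change this curve. So the choices can be averaged by a partition of unity on the space of spectral curves, and the result is invertible. This gives Theorem \ref{thm-homeo}. Blow-ups of K3 surfaces and tori are treated by restricting to the exceptional curve, in the spirit of \cite{Gas}.

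On a projective surface we send a bundle $E$ with a section of $E(m)$ to the zeros of the section, decorated with their residues. The space of such zero data is local on $X$. We compute its homology by the scanning methods of McDuff \cite{McD} and Segal \cite{Seg79}, in a local-to-global form close to that of Kupers and Miller \cite{KM}. The data which come from a global bundle satisfy linear equations, so what is needed is a Lefschetz theorem.

We first prove such a theorem for torsion-free sheaves. We cross the walls for pairs studied by Thaddeus \cite{Tha} and Mochizuki \cite{Moc}, and control each wall by hyperbolic localization and Artin vanishing. The use of a fixed ample curve in this step is inspired by \cite{OG,Li}. We then remove the singular sheaves by an induction on the homological degree. Here we follow the dictionary of \cite{Zhou}: a sheaf of colength $j$ in its double dual stands for an instanton of charge $k-j$ with $j$ bubbles.

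\subsection*{Notation and Conventions}
\begin{itemize}
\item $C$ denotes a constant which does not depend on $k$ and may change from line to line.
\item $K$ is the canonical bundle, $X^{[n]}$ the Hilbert scheme of $n$ points, and $\ad E$ the sheaf of traceless endomorphisms.
\item Dimensions of complex spaces and stacks are complex dimensions. Stability always means slope stability.
\end{itemize}

\section{Preliminaries}

\subsection{Definitions}

We fix a field $\F$ of coefficients; no constant below depends on it. For $q\in\mathbb R$, a map is \emph{$q$-acyclic} if its relative homology vanishes in degrees $\le q$. The homology of a quotient stack is that of its Borel construction. By the Serre spectral sequence, a map is $q$-acyclic if and only if its pull-back to a principal bundle with connected structure group is. A map which is $q$-acyclic for every $\F$ is an isomorphism on integral homology in degrees $\le q-2$.

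By the Donaldson--Uhlenbeck--Yau theorem \cite{DK,UY}, $M_{r,k}(X,\omega)$ is homeomorphic to the moduli space of stable holomorphic bundles with trivial determinant. Let $N\subset M_k$ be open and $S\subset X$ finite and non-empty. Let $N^S$ be the space of bundles in $N$ with a trivialization of the determinant and compatible frames at the points of $S$. Its universal bundle is classified by a map $N^S\to\B^S_k$, where $\B^S_k$ is the component of $\operatorname{Map}((X,S),(BSU(2),*))$ with $c_2=k$. Up to homotopy, this map is the pull-back of $N\to\B^*_k$ to a principal bundle with group $SU(2)^S/\pm1$.

\begin{definition}
We say that $N$ \emph{has range $q$} if $N\to\B^*_k$, or equivalently $N^S\to\B^S_k$, is $q$-acyclic.
\end{definition}

The second description does not involve the metric.

\subsection{Three topological lemmas}

We say that a complex space has \emph{depth $\ge d$} if it is locally the zero set of $e$ holomorphic functions on a manifold of dimension at least $d+e$, for some $e$. By Kuranishi theory $M_k$ has depth $\ge 4k-C$.

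\begin{lemma}\label{lem-depth}
Let $Y$ have depth $\ge d$.
\begin{enumerate}
\item If $Z\subset Y$ is closed analytic, then $Y\setminus Z\to Y$ is $(d-\dim Z-1)$-acyclic.
\item Let $Y\to Y'\to Y''$ be morphisms of varieties. Suppose that the first is affine, the second is proper with fibres of dimension $\le n$, and $Y''$ is affine. Then $H^i_c(Y)=0$ for $i<d-n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Restriction to the zero set of one function lowers perverse degrees by at most one, so $\F_Y\in{}^pD^{\ge d}$. Hence $i_Z^!\F_Y\in{}^pD^{\ge d}(Z)\subset D^{\ge d-\dim Z}$, which gives (1). For (2), $f_!$ is left perverse exact when $f$ is affine, and lowers perverse degrees by at most $n$ when $f$ is proper with fibres of dimension $\le n$ \cite[4.1.2, 4.2.4]{BBD}.
\end{proof}

\begin{lemma}\label{lem-strata}
Let $Y'$ be a locally closed complex submanifold of a complex manifold $Y$. Suppose $Y$ has a finite filtration by closed subsets whose successive differences $\Sigma$ are complex submanifolds transverse to $Y'$. Let $Y_0$ be the open stratum. Suppose that $\Sigma\cap Y'\to\Sigma$ is $(q-2\operatorname{codim}\Sigma)$-acyclic for all other strata. Then $H_i(Y_0,Y_0\cap Y')\to H_i(Y,Y')$ is surjective for $i\le q$ and injective for $i\le q-1$.
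\end{lemma}

\begin{proof}
Add the strata one at a time. By the Thom isomorphism, the third term of each long exact sequence is $H_{i-2\operatorname{codim}\Sigma}(\Sigma,\Sigma\cap Y')$.
\end{proof}

\begin{lemma}\label{lem-subm}
Let $Y$ and $Y'$ map to a complex manifold $R$ by submersions or fibre bundles. A map $Y\to Y'$ over $R$ which is $q$-acyclic on every fibre is $q$-acyclic.
\end{lemma}

\begin{proof}
We use only that both maps are locally projections of products, and we allow empty fibres. So, after exhausting $R$ and doubling, we may assume that $R$ is a closed oriented manifold, of real dimension $n$. For compact $Q\subset R$ let $h_*(Q)$ be the relative homology of the map of pairs $(Y,Y\setminus Y_Q)\to(Y',Y'\setminus Y'_Q)$. These groups have Mayer--Vietoris sequences and take decreasing intersections to direct limits. By the Thom isomorphism, $h_i(\mathrm{pt})=0$ for $i\le q+n$.

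We claim that $h_i(Q)=0$ for $i\le q+n-d$ if $Q$ is a polyhedron of dimension $d$. Cut $Q$ in two along a polyhedron of dimension $d-1$. By induction on $d$, a non-zero class remains non-zero on one of the pieces. Repeating this, we get a non-zero class on a point, which is impossible. Now take $Q=R$.
\end{proof}

\subsection{Dimension estimates}

In this subsection $X$ is projective, $H$ is a very ample divisor, and $M_k=M_k(X,H)$. We recall the generic smoothness theorem.

\begin{theorem}[{\cite[Theorem B]{OG}}]\label{thm-OG}
For every line bundle $N$ there is $\delta_0>0$ such that the bundles $E\in M_k$ with $H^0(\ad E\otimes N)\neq0$ form a subset of dimension at most $(4-\delta_0)k+C$.
\end{theorem}

Taking $N=K$ gives $\dim M_k\le 4k+C$. Call a set of K\"ahler classes \emph{tame} if $\beta\cdot K$ is bounded on it and $\beta-\epsilon_0H$ is nef for all its members $\beta$, with a fixed $\epsilon_0>0$.

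\begin{lemma}\label{lem-wall}
Let $\beta$ belong to a tame set. Consider the torsion-free sheaves of rank two with trivial determinant and $c_2=k$ which have a saturated subsheaf $G$ of rank one with $c_1(G)\cdot\beta'=0$ for some $\beta'\in[H,\beta]$. They form a stack of dimension at most $3k+C$, with $C$ independent of $\beta$.
\end{lemma}

\begin{proof}
Put $\gamma=c_1(G)$ and let $G'$ be the quotient. The colengths of $G$ and $G'$ in their double duals add up to $n=k+\gamma^2$. The stack of such extensions has dimension at most $2n+C-\chi(G',G)+\max\dim\Ext^2(G',G)$. By Riemann--Roch and Serre duality this is at most
\begin{equation}\label{eq-wall}
3k+\gamma^2+\gamma\cdot K+\max h^0(K\otimes(\det G)^{-2})+C .
\end{equation}
The Hodge index theorem gives $(\gamma\cdot K)^2\le-\gamma^2\big((K\cdot\beta')^2/\beta'^2-K^2\big)\le-C\gamma^2$, so $\gamma^2+\gamma\cdot K\le C$. If $K-2\gamma$ is effective, then $\epsilon_0H\cdot(K-2\gamma)\le\beta'\cdot K\le C$. So the $h^0$ term is bounded as well.
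\end{proof}

\begin{lemma}\label{lem-reg}
For every $\epsilon>0$ there is $\delta_0>0$ such that the bundles in $M_k$ which are not $\lfloor\epsilon k\rfloor$-regular form a subset of dimension at most $(4-\delta_0)k+C$.
\end{lemma}

\begin{proof}
Fix a large integer $c$ and put $m_1=\lfloor\epsilon k/2\rfloor$. By Theorem \ref{thm-OG} we may assume that $H^0(\ad E\otimes K(cH))=0$. Let $A$ be an integral component of a curve in $|cH|$, with normalization $\nu:\tilde A\to X$. Then $H^2(\ad E(-A))=0$, so $H^1(\ad E)\to H^1(\nu^*\ad E)$ is onto. By the Harder--Narasimhan stratification on $\tilde A$, the bundles for which $\nu^*E$ has a quotient line bundle of degree $\le-t$ have codimension at least $2t-C$.

The curves $A$ form a bounded family, and the structure sheaf of any $D\in|cH|$ is filtered by line bundles of bounded degree on such curves. Hence, outside a subset of codimension $2m_1-C$, we have $H^1(E(i)|_D)=0$ for all $D\in|cH|$ and $i\ge m_1$. For such $E$, every non-zero section of $\OO(cH)$ maps $H^1(E(i-c))$ onto $H^1(E(i))$. By Hopf's lemma on bilinear maps without zero divisors,
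\[
h^1(E(i-c))\ge h^1(E(i))+h^0(cH)-1\qquad\text{if } i\ge m_1\text{ and } h^1(E(i))\ne0 .
\]
The Le Potier--Simpson estimate \cite[Section 3.3]{HL} gives $h^0(E(i))\le H^2(i+C)^2$. For large $i$ stability gives $h^2(E(i))=0$, so $h^1(E(i))\le k+C_0i$, where $C_0$ does not depend on $c$. Since $h^0(cH)/c\to\infty$, we can choose $c$ so that $h^1(E(\lfloor\epsilon k\rfloor-1))=0$ for all large $k$.
\end{proof}

\section{Instantons on non-algebraic surfaces}\label{sec-nonalg}

In this section we prove Theorem \ref{thm-homeo}. We then deduce Theorem \ref{thm-main} from the following statement, which is proved in Sections \ref{sec-lef} and \ref{sec-bundles}.

\begin{theorem}\label{thm-proj}
Let $X$ be projective and fix a tame set of K\"ahler classes. There are $\delta,C>0$ such that $M_k(X,\beta)$ has range $\delta k-C$ for all $k$ and all $\beta$ in this set.
\end{theorem}

We use the classification of surfaces \cite{BHPV}. A compact K\"ahler surface of algebraic dimension two is projective. In algebraic dimension one it has an elliptic fibration. In algebraic dimension zero it is obtained from a K3 surface or a torus by blowing up.

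\subsection{Twisting an elliptic surface}

Suppose $X$ has algebraic dimension one. Let $\pi:X\to B$ be its elliptic fibration and $f$ the class of a fibre. Every line bundle on $X$ has degree zero on the fibres. Otherwise there would be a line bundle of positive square, and $X$ would be projective.

Fix a disk $\Delta\subset B$, with coordinate $w$, over which the fibres are smooth. We write them as $X_w=\C^*/\gamma(w)^{\Z}$, with $0<|\gamma|<1$ and coordinate $e^z$ on $\C^*$. For $h\in C_c^\infty(\Delta)$ let $X_h$ be the complex structure which agrees with $X$ outside $\pi^{-1}\Delta$, and whose $(0,1)$-vectors over $\Delta$ are spanned by
\[
\partial_{\bar z}\quad\text{and}\quad\partial_{\bar w}+h\,\partial_z .
\]
These two fields commute, so $X_h$ is integrable. The map $\pi$ is still holomorphic and has the same fibres.

Let $\mathcal L$ be the line bundle on $B$ whose sections are the holomorphic vector fields tangent to the fibres. A smooth section $u$ of $\mathcal L$ has a time-one flow $\exp u$, which is a diffeomorphism of $X$. On the smooth fibres it is a translation $z\mapsto z+u(w)$. Therefore
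\begin{equation}\label{eq-exp}
\exp u:X_h\to X_{h'}\ \text{ is biholomorphic if }\ \bar\partial u=(h'-h)\,d\bar w\otimes\partial_z .
\end{equation}

\begin{lemma}\label{lem-twist}
There is $h_0$ such that $Y=X_{h_0}$ is projective. For every disk $\Delta'\subset\Delta$ there are $h\in C_c^\infty(\Delta')$ and $u\in C^\infty(B,\mathcal L)$ with $\bar\partial u=(h_0-h)\,d\bar w\otimes\partial_z$.
\end{lemma}

\begin{proof}
A holomorphic two-form on $X$ is $\Omega=a(w)\,dw\wedge dz$ over $\Delta$. The holomorphic two-forms on $X_h$ are the forms $\Omega_h=\Omega-ah\,dw\wedge d\bar w$, and
\[
[\Omega_h]=[\Omega]-\Big(\int_\Delta ah\,dw\wedge d\bar w\Big)f .
\]
Since $X$ is K\"ahler, $f\neq0$, so there is an integral class $c$ with $c\cdot f>0$. The map $\Omega\mapsto a$ is injective. Hence we can choose $h_0$ so that $c\cdot[\Omega_{h_0}]=0$ for all $\Omega$. Then $c$ is the class of a line bundle on $X_{h_0}$, and $(c+nf)^2>0$ for large $n$. So $X_{h_0}$ is projective.

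By Serre duality, the equation for $u$ is solvable when $h_0-h$ annihilates the finite-dimensional space $H^0(K_B\otimes\mathcal L^{-1})$. This space injects into its restriction to $\Delta'$, so a suitable $h$ exists.
\end{proof}

\subsection{Twisting bundles}

We recall Atiyah's classification \cite{Ati} of semistable bundles of degree zero on $\C^*/\gamma^{\Z}$. A matrix $A\in GL_r$ defines a bundle
\[
V_A=(\C^*\times\C^r)/\big((\zeta,v)\sim(\gamma\zeta,Av)\big).
\]
For $r=1$ we obtain the line bundles $V_\lambda$ of degree zero. Fix $\rho>0$, and let $V$ be a bundle of degree zero with $\Hom(V_\lambda,V)=0$ for all $|\lambda|=\rho$. Then $V\cong V_A$ for a matrix $A$ with eigenvalues in the annulus $\rho|\gamma|<|\lambda|<\rho$. The homomorphisms between two such bundles are the constant intertwining matrices.

It follows that the trivial connection on $\C^*\times\C^r$ induces a holomorphic connection $\nabla^\rho$ on $V$ which is compatible with all homomorphisms. In particular it preserves every subbundle of degree zero. The family $A\mapsto V_A$ is versal, so $\nabla^\rho$ depends smoothly on parameters. When $\det V$ is trivial, we subtract a multiple of $dz\otimes\mathrm{id}$ so that $\nabla^\rho$ induces the trivial connection on $\det V$. This does not affect the invariant subbundles.

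Let $\mathcal N(X)$ and $\mathcal N(Y)$ be the sets of isomorphism classes of rank $r$ bundles with trivial determinant and $c_2=k$ which are semistable on a general fibre.

\begin{proposition}\label{prop-transform}
There is a bijection $E\mapsto E'$ from $\mathcal N(X)$ to $\mathcal N(Y)$ with the following properties.
\begin{enumerate}
\item It and its inverse take continuous families of $\bar\partial$-operators to continuous families.
\item As a smooth bundle $E'=(\exp u_E)_*E$, where $u_E\in C^\infty(B,\mathcal L)$ depends continuously on $E$.
\item It induces a bijection between the saturated subsheaves of $E$ and of $E'$ which have degree zero on the fibres, and this bijection preserves rank and $c_1$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a bundle $E$ in $\mathcal N(X)$ or $\mathcal N(Y)$, define its spectral set
\[
\operatorname{Sp}(E)=\{(w,\lambda)\in\Delta\times\C^*:\Hom(V_\lambda,E|_{X_w})\neq0\}.
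\]
It depends only on the restrictions of $E$ to the fibres. It is unchanged by fibre translations, because these fix the $V_\lambda$. Since $\chi(V_\lambda,E|_{X_w})=0$, it is locally the zero set of a holomorphic determinant, which is not identically zero and varies continuously with $E$. By Hurwitz's theorem, $\operatorname{Sp}$ is a continuous map to the metrizable space $\mathfrak S$ of closed subsets of $\Delta\times\C^*$, with the topology of local Hausdorff convergence.

A \emph{chart} $i$ consists of a disk $\Delta_i\Subset\Delta$ and a number $\rho_i>0$. Let $\mathfrak S_i\subset\mathfrak S$ be the open set of closed subsets which miss $\overline{\Delta}_i\times\{|\lambda|=\rho_i\}$. Every $\operatorname{Sp}(E)$ lies in some $\mathfrak S_i$. Choose a locally finite partition of unity $\{\phi_i\}$ on $\bigcup\mathfrak S_i$ subordinate to this cover. For each chart choose $h_i\in C_c^\infty(\Delta_i)$ and $u_i$ as in Lemma \ref{lem-twist}.

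Let $E\in\mathcal N(X)$. Evaluating the $\phi_i$ at $\operatorname{Sp}(E)$, put
\[
h_E=\sum\phi_ih_i,\qquad u_E=\sum\phi_iu_i,\qquad \mathcal D_E=\sum\phi_ih_i\,\nabla^{\rho_i}_{\partial_z}.
\]
Each non-zero term of $\mathcal D_E$ is defined on the support of $h_i$. Let $\nabla_{\bar z}$ and $\nabla_{\bar w}$ be the components of $\bar\partial_E$ over $\Delta$. The operators
\begin{equation}\label{eq-newdbar}
\nabla_{\bar z}\quad\text{and}\quad\nabla_{\bar w}+\mathcal D_E
\end{equation}
lift the vector fields $\partial_{\bar z}$ and $\partial_{\bar w}+h_E\partial_z$. They commute, because the connections $\nabla^{\rho_i}$ are holomorphic along the fibres. So they define a holomorphic bundle on $X_{h_E}$, equal to $E$ outside $\pi^{-1}\Delta$, and its determinant is trivial. By \eqref{eq-exp}, $\exp u_E:X_{h_E}\to Y$ is biholomorphic. Let $E'$ be the image of this bundle.

The operation \eqref{eq-newdbar} does not change the restrictions to the fibres, so $\operatorname{Sp}(E')=\operatorname{Sp}(E)$. Thus $h_E$ and $u_E$ can be read off from $E'$. We recover $E$ by pulling back by $\exp u_E$ and subtracting $\mathcal D_E$. This inverse construction applies to every bundle in $\mathcal N(Y)$. Properties (1) and (2) follow from the formulas.

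For (3), let $G\subset E$ be saturated and of degree zero on the fibres. On a fibre where $E$ is semistable, $G$ restricts to a subsheaf of degree zero, hence to a subbundle. So $G$ is preserved by $\mathcal D_E$ and defines a subsheaf of $E'$. It has the same $c_1$, since $\exp u_E$ is isotopic to the identity. The same argument applies to the inverse.
\end{proof}

\subsection{Proof of Theorem \ref{thm-homeo}}\label{subsec-homeo}

If $X$ is projective, take $Y=X$.

Suppose $X$ is a K3 surface or a torus. Replacing $\omega$ by the Ricci-flat metric in its class does not change the stable bundles. This metric is hyperk\"ahler, and the instanton equation is the same for all complex structures in its twistor sphere. Take an integral class $c$ with $c^2>0$. Its self-dual part is a multiple of the K\"ahler form of one of these structures. For that structure $c$ has type $(1,1)$, so the surface is projective.

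It remains to treat algebraic dimension one. We first show that \emph{every bundle $E$ on $X$ with trivial determinant is semistable on a general fibre}. If not, then on a general fibre $E^{\otimes2r}$ has a semistable summand of slope at least $2$, and this summand is globally generated. The image of $\pi^*\pi_*E^{\otimes 2r}\to E^{\otimes2r}$ then has positive degree on the fibres, which is impossible on $X$.

All subsheaves on $X$ have degree zero on the fibres. So Proposition \ref{prop-transform} identifies $M_{r,k}(X,\omega)$ with the set $N$ of bundles in $\mathcal N(Y)$ satisfying
\[
c_1(G)\cdot[\omega]<0\quad\text{for all saturated subsheaves $G$ of intermediate rank with }c_1(G)\cdot f=0 .
\]
Let $\alpha\in NS(Y)_{\mathbb R}$ be the class which has the same pairing with $NS(Y)$ as $[\omega]$. It is positive on all components of fibres. Hence $\alpha_n=\alpha+nf$ is ample for all real $n\ge n_0$. A bundle lies in $N$ if and only if it is $\alpha_n$-stable for all sufficiently large $n$, because the $\alpha_{n_0}$-degrees of its subsheaves are bounded above.

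We check that ``sufficiently large'' depends only on $r$ and $k$. If the stability of $E$ changes at $n$, then $E$ is $\alpha_n$-semistable and has a saturated subsheaf whose first Chern class $\eta$ satisfies $\eta\cdot\alpha_n=0$ and $\eta\cdot f\neq0$. Bogomolov's inequality for this subsheaf and its quotient gives $-\eta^2\le rk$. The Hodge index theorem gives
\[
1\le(\eta\cdot f)^2\le-\eta^2\,\frac{(\alpha\cdot f)^2}{\alpha^2+2n\,\alpha\cdot f}.
\]
So $n$ is bounded in terms of $r$ and $k$, and $N=M_{r,k}(Y,\alpha_n)$ for large $n$.

The bijection is a homeomorphism by Proposition \ref{prop-transform}(1). The isotopy $\exp(tu_E)$ gives a concordance between the two universal families, so the maps to $\B^*_{r,k}$ are homotopic. \qed

\subsection{Proof of Theorem \ref{thm-main}}

In each case of Section \ref{subsec-homeo}, the classes $\omega'$ lie in a tame set. For the ray $\{\alpha_n\}_{n\ge n_0}$ this holds because $f$ is nef and $K\cdot f=0$. So Theorem \ref{thm-proj} gives the linear range when $X$ is minimal or has a non-constant meromorphic function. The remaining surfaces are covered by induction on the number of blow-ups, using the next proposition.

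\begin{proposition}
Let $X$ be K\"ahler of algebraic dimension zero, and let $\sigma:\hat X\to X$ be the blow-up of a point $x$. If $M_k(X,\omega)$ has range $\delta\sqrt k-C$ for all $k$, then so does $M_k(\hat X,\hat\omega)$ for any K\"ahler class $\hat\omega$, with other constants.
\end{proposition}

\begin{proof}
\emph{Step 1. Bundles without subsheaves.} On both surfaces the N\'eron--Severi lattice is negative definite, and every line bundle has $h^0\le1$. Let $M^\circ_k\subset M_k$ consist of the bundles with no subsheaf of rank one. A saturated subsheaf of rank one has $c_1^2\ge-k$, so it lies in one of finitely many compact components of the Picard group. Hence the complement of $M_k^\circ$ is closed analytic. By \eqref{eq-wall} it has dimension at most $3k+C$. By Lemma \ref{lem-depth} we may replace $M_k$ by $M^\circ_k$.

Let $D$ be the exceptional curve. The canonical divisor of $\hat X$ is effective. So for $n\ge0$ a section of $\ad E\otimes K(nD)$ is a meromorphic endomorphism of $E$, and its eigenvalues are constant. If it is non-zero, it produces a subsheaf of rank one. Thus
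\begin{equation}\label{eq-unobs}
H^2(\ad E(-nD))=0\qquad\text{for } E\in M^\circ_k(\hat X),\ n\ge0 .
\end{equation}

\emph{Step 2. Germs along $D$.} Put $a=\lfloor\sqrt k/2\rfloor$ and $n=2a+1$. Let $\tilde V$ be an $SL_2$-bundle near $D$ with $\tilde V|_D=\OO(b)\oplus\OO(-b)$, where $0\le b\le a$. Perform elementary modifications along the summand of lower degree. If the two degrees differ by $d>0$, one modification lowers $d$ by at least one and lowers $4c_2-c_1^2$ by $2d-1$. After at most $2a$ steps we reach a twist of a bundle pulled back from $X$. So there is a free module $V'$ at $x$ with
\begin{equation}\label{eq-lattice}
\sigma^*V'(-aD)\subset\tilde V\subset\sigma^*V'(aD).
\end{equation}
Replacing $\tilde V$ by $\sigma^*V'$ lowers $c_2$ by an integer $j$ with $0\le j\le a^2$.

We have $H^1(\ad\tilde V|_D\otimes\OO(i))=0$ for $i\ge n$. Hence every $SL_2$-bundle $V$ on $nD$ with $b\le a$ extends to a germ $\tilde V$, and every isomorphism over $nD$ between two such germs extends to the germs. Let $\mathsf U$ be the group of automorphisms of $\tilde V$ which are trivial on $nD$. By \eqref{eq-lattice} it lies between the congruence subgroups of $SL(V')$ of levels $\mathfrak m_x^{n+2a}$ and $\mathfrak m_x$.

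\emph{Step 3. Comparison.} Write the stack of $SL_2$-bundles on $nD$ with $b\le a$ as $[R/GL_N]$, with $R$ smooth. Restriction from $nD$ to $D$ does not change its homotopy type. By \cite{AB}, the stack of all $SL_2$-bundles on $D$ has the homotopy type of $\operatorname{Map}(D,BSU(2))$, and the types $b>a$ have codimension greater than $2a$. So the map from $[R/GL_N]$ to this mapping space is $2a$-connected.

By \eqref{eq-unobs}, restriction to $nD$ is a submersion on $M_k^\circ(\hat X)$. In particular the open subset $N$ where $b\le a$ has a complement of codimension greater than $2a$. Let $S$ be a point off $D$. Define $Y\to R$ and $Y'\to R$ as follows. The fibre $Y_V$ consists of bundles in $N^S$ with an isomorphism to $V$ over $nD$. The fibre $Y'_V$ classifies topological bundles on $\hat X$ with $c_2=k$, framed at $S$, with an isomorphism to $V$ over $D$. Then $Y\to R$ is a submersion and $Y'\to R$ is a fibre bundle. By the previous paragraph it suffices to prove that $Y\to Y'$ is $(\delta'\sqrt k-C)$-acyclic for some $\delta'>0$.

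By Lemma \ref{lem-subm} we may check this on fibres. Glue in $\sigma^*V'$ in place of $\tilde V$. This identifies $Y'_V$ with $\B^{S\cup x}_{k-j}(X)$ up to homotopy. It identifies $Y_V$ with the quotient by $\mathsf U$ of the space of bundles in $M^\circ_{k-j}(X)^S$ with a germ of a frame at $x$. By Step 2, this quotient is a bundle over $M^\circ_{k-j}(X)^{S\cup x}$ whose fibre is a homogeneous space of a unipotent group, hence contractible. Since $k-j\ge3k/4$, the hypothesis applies.
\end{proof}

\section{A Lefschetz theorem for pairs}\label{sec-lef}

From now on $X$ is projective and stability refers to a very ample $H$. For a small constant $\epsilon>0$ and large $k$, put
\[
m=\lfloor\epsilon k\rfloor,\qquad L=\OO(2mH),\qquad\ell=k+m^2H^2 .
\]
We consider torsion-free sheaves $F$ of rank two with $\det F\cong L$ and $c_2(F)=\ell$. These are the twists $E(m)$ of the sheaves with trivial determinant and $c_2=k$. Let $\mathcal M$ be the stack of semistable ones.

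For a section $s\neq0$ of $F$, let $A(s)$ be the divisorial part of its zero locus in $F^{\vee\vee}$. Let $\PP$ be the stack of pairs $(F,s)$ with $s\ne0$ and $A(s)\cdot H\le mH^2$. This is an open condition on pairs. The stack $\PP$ is of finite type, since $F$ is an extension of two rank one sheaves from bounded families. Let $\PP^{ss}$ and $\PP^{tf}$ be the open substacks where $F$ is semistable and where $F/\OO s$ is torsion-free, respectively.

\begin{theorem}\label{thm-lef}
If $\epsilon$ is small enough, the three maps
\[
\mathcal M\longleftarrow\PP^{ss}\longrightarrow\PP\longleftarrow\PP^{tf}
\]
are $(m-C)$-acyclic.
\end{theorem}

For the first map, note that $\PP^{ss}$ is the complement of the zero section in the cone $p$ over $\mathcal M$ with fibres $H^0(F)$. The local cohomology of a cone along its zero section is $p_!\F$. The fibres have dimension at least $\chi(F)\ge m$, so this complex lives in degrees $\ge2m$. The rest of this section treats the other two maps.

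\subsection{Hyperbolic localization}

Fix the Chern classes of two torsion-free sheaves $G,G'$ of rank one. Let $\mathcal Z$ be the stack of split pairs $(G\oplus G',s')$ with $0\ne s'\in H^0(G')$ and determinant $L$. Two \emph{opposite} stacks of filtered pairs map to $\mathcal Z$:
\begin{itemize}
\item[(I)] $0\to G\to F\to G'\to0$ with $s\mapsto s'$. The fibre is $\Ext^1(G'/\OO s',G)$.
\item[(II)] $0\to G'\to F\to G\to0$ with $s=s'$. The fibre is $\Ext^1(G,G')$, provided that $\Hom(G,G')=0$.
\end{itemize}

\begin{lemma}\label{lem-braden}
Let $\mathcal X\subset\PP$ be an open substack containing these split pairs. Suppose that one of the two stacks, $\mathcal S$, maps properly and injectively to $\mathcal X$, and that the opposite one, $p:\mathcal S^-\to\mathcal Z$, has vector spaces as fibres. If $H^i(\mathcal Z,p_!\F)=0$ for $i\le q$, then $\mathcal X\setminus\mathcal S\to\mathcal X$ is $q$-acyclic.
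\end{lemma}

\begin{proof}
Write $\mathcal X=[R/GL_N]$, where $R$ is the quasi-projective scheme of pairs with a basis of $H^0(F(n))$, for $n\gg0$. A splitting $\C^N=H^0(G(n))\oplus H^0(G'(n))$ defines a one-parameter subgroup which acts trivially on the second summand. Let $R^0$ be the part of its fixed locus lying over $\mathcal Z$. Let $\pi^\pm:R^\pm\to R^0$ be the attracting and repelling sets, and $P^\pm$ the corresponding parabolic subgroups. We choose the sign so that $\mathcal S=[R^+/P^+]$ and $\mathcal S^-=[R^-/P^-]$. Put $d=\dim GL_N/P^+$.

The preimage $S\subset R$ of $\mathcal S$ is closed and homeomorphic to $GL_N\times_{P^+}R^+$. Hence $i_{R^+}^!\F=(i_S^!\F)|_{R^+}[-2d]$. Braden's theorem \cite{Bra} states that
\[
\pi^+_*\,i_{R^+}^!\F\cong\pi^-_!\F .
\]
It applies here because $R$ is closed in an invariant open subset of a projective space. The map $R^-\to R^0\times_{\mathcal Z}\mathcal S^-$ is an affine bundle of rank $d$. So the right-hand side is the pull-back of $p_!\F[-2d]$. Therefore $H^i(R^+,i_S^!\F)=H^i(R^0,p_!\F)$, which vanishes for $i\le q$. The Leray spectral sequence of $S\to GL_N/P^+$ now gives $H^i_S(R)=0$ for $i\le q$.
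\end{proof}

We will stratify $\PP$ by the Chern classes of a canonical saturated subsheaf of rank one. We remove the strata in order of decreasing degree of this subsheaf and, for equal degrees, of increasing colength in its double dual. Passing to the saturation of a subsheaf moves it earlier in this order. So at each stage the stratum is the injective image of a relative Quot scheme, which is proper. In both applications the associated split pair lies in the same stratum. Thus only the vanishing hypothesis of Lemma \ref{lem-braden} needs to be checked.

\subsection{Sections vanishing on a curve}

Let $G'$ be the saturation of $\OO s$, so $G'=I_{Z'}(A)$ with $A=A(s)$. The stratum $A=0$ is $\PP^{tf}$. The other strata are of type (II). The fibres of the opposite stack have dimension at least
\[
-\chi(G'/\OO s,G)=A\cdot\big(2mH-\tfrac32A-\tfrac12K\big)+\operatorname{length}Z' .
\]
By the Hodge index theorem, $A^2\le(A\cdot H)^2/H^2\le m\,A\cdot H$. Also $|A\cdot K|\le C\,A\cdot H$, since $A$ is effective. So this dimension is at least $m/2-C$, and $p_!\F$ lives in degrees $\ge m-C$. By Lemma \ref{lem-braden}, $\PP^{tf}\to\PP$ is $(m-C)$-acyclic.

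\subsection{Unstable sheaves}

If $F$ is unstable, let $G$ be its maximal destabilizing subsheaf. Since $A(s)\cdot H\le mH^2$, we have $s\notin G$. So the strata are of type (I), with
\[
G=I_{Z_1}(2mH-A),\qquad G'=I_{Z_2}(A),
\]
where $A$ is effective and $A\cdot H<mH^2$. In particular $\Hom(G,G')=0$. Put $\eta=2mH-2A$ and $\ell_i=\operatorname{length}Z_i$. Then
\begin{equation}\label{eq-numerics}
\ell_1+\ell_2=k+\tfrac14\eta^2,\qquad-\chi(G,G')=\ell_1+\ell_2-\tfrac12\eta\cdot(\eta+K)-\chi(\OO),
\end{equation}
and $|\eta\cdot K|,|\eta\cdot H|\le Cm$. The constants in this subsection do not depend on $\epsilon$.

Up to the automorphisms of $G$, the stack $\mathcal Z$ is the product of $X^{[\ell_1]}$ and the space of pairs $(G',s')$. Since $X^{[\ell_1]}$ is compact, the Leray spectral sequence allows us to fix $(G',s')$. It therefore suffices to prove the following, and then to choose $\epsilon$ so that $k-Cm>m$.

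\begin{proposition}
Let $\mathcal C\to X^{[\ell_1]}$ be the cone with fibres $\Ext^1(G,G')$. Then $H^i_c(\mathcal C)=0$ for $i<k-Cm$.
\end{proposition}

\begin{proof}
Fix a smooth curve $D\in|H|$. By additivity and the Leray spectral sequence with compact supports, we may fix the cycle of the part of $Z_1$ supported on $D$. Let $n$ be the length of the remaining part.

The punctual Hilbert scheme of length $a$ at a point of $D$ is paved by Gr\"obner cells. On each cell the length $t$ of the scheme-theoretic intersection with $D$ is constant, and the cell is an affine space of dimension $a-t$; see \cite{ES} and \cite[Corollary 3.1]{CV}. So it suffices to prove the vanishing for the restriction of $\mathcal C$ to a set
\[
Y=(X\setminus D)^{[n]}\times\mathbb A^{\ell_1-n-t},
\]
on which $Z_1\cap D$ has constant length $t$. We give two estimates.

First, $R\Hom(G,G')$ is locally represented by a map of vector bundles in degrees $1$ and $2$. So $\mathcal C|_Y$ has depth $\ge\dim Y-\chi(G,G')$. It is affine over $Y$. The variety $Y$ is proper over the affine variety $\operatorname{Sym}^n(X\setminus D)\times\mathbb A^{\ell_1-n-t}$, with fibres of dimension at most $n$. By Lemma \ref{lem-depth} and \eqref{eq-numerics}, $H^i_c(\mathcal C|_Y)=0$ for
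\[
i<\ell_1-t-\chi(G,G')=2k-(\ell_2+t)-\tfrac12\eta\cdot K-\chi(\OO).
\]
This proves the claim if $\ell_2+t\le k$.

Second, apply $\Hom(G,-)$ to $0\to G'\to\OO(A)\to\OO_{Z_2}\to0$. Since $\chi(G,\OO_{Z_2})=\ell_2$ and $\Ext^2(G,\OO_{Z_2})=0$, Serre duality gives
\[
\dim\Ext^1(G,G')\ge\ell_2+h^1(I_{Z_1}\otimes K(\eta))\ge\ell_2+t-h^0(K(\eta)|_D)\ge\ell_2+t-Cm .
\]
The middle inequality holds because restriction to $Z_1\cap D$ factors through $H^0(K(\eta)|_D)$. If $\ell_2+t>k$, all fibres of $\mathcal C|_Y$ are vector spaces of dimension at least $k-Cm$, and the claim follows again.
\end{proof}

This completes the proof of Theorem \ref{thm-lef}.

\section{From sheaves to bundles}\label{sec-bundles}

In this section we prove Theorem \ref{thm-proj}. By Lemmas \ref{lem-depth} and \ref{lem-wall}, the intersection of $M_k(X,\beta)$ and $M_k(X,H)$ maps to both by $(k-C)$-acyclic maps. So it suffices to treat $M_k=M_k(X,H)$.

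\subsection{Zero data}

A \emph{zero datum} of length $n$ is a pair $z=(Z,\xi)$, where $Z\in X^{[n]}$ and $\xi$ is a linear form on $H^0(K\otimes L|_Z)$. These form a vector bundle $V_n$ over $X^{[n]}$, of total dimension $3n$. Data with disjoint supports can be added. For $U\subset X$ open, let $W_n(U)\subset V_n$ be the open set of data supported in $U$ for which $\xi$ generates the dual of $H^0(K\otimes L|_Z)$ as an $\OO_Z$-module. Put $W(U)=\coprod_nW_n(U)$.

A \emph{triple} consists of a rank two sheaf $F$, an isomorphism $\det F\cong L$, and a section $s$. We recall Serre's construction; see \cite{GH} and \cite[Section 5.1]{HL}.
\begin{itemize}
\item[(S1)] A locally free triple on $U$ whose section $s=(s_1,s_2)$ has finite zero scheme $Z$ defines a datum in $W(U)$, with $\xi(g)=\sum\operatorname{Res}g/(s_1s_2)$. If $U$ is Stein, every datum in $W(U)$ comes from a triple, unique up to isomorphism. Its automorphisms are $1+u\,s\otimes s$, with $u$ a section of $L^{-1}$. The same holds in families.
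\item[(S2)] Let $\Phi:V_\ell\to H^0(K\otimes L)^*$ be the restriction of $\xi$ to global sections. Since $H^0(L^{-1})=H^1(L^{-1})=0$, the set $\Phi^{-1}(0)$ parametrizes the triples on $X$ with $c_2=\ell$ and $F/\OO s$ torsion-free. Thus $\PP^{tf}=[\Phi^{-1}(0)/\C^*]$. The sheaf $F$ is locally free exactly where $\xi$ generates. Its double dual has the datum $z'$ obtained by replacing $Z$ with the subscheme defined by the annihilator of $\xi$.
\end{itemize}

Let $\Gamma(U)$ be the classifying space of topological triples on $X$ whose section has no zeros outside $U$. Up to homotopy, it is the space of sections of a bundle with fibre $BSU(2)$ which are trivial outside $U$. For connected $U$ its components $\Gamma_n(U)$ are indexed by $c_2=n$.

The local triples of (S1) on $W(X)\times X$ glue up to an obstruction in $H^2$ with coefficients in $L^{-1}$. With continuous coefficients $H^1$ and $H^2$ vanish. So they glue to a topological triple, unique up to isomorphism. It is classified by a map $\kappa$ which sends $W(U)$ to $\Gamma(U)$. The next theorem is proved in Appendix \ref{sec-app}.

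\begin{theorem}\label{thm-scan}
Let $U$ be the interior of a compact connected domain with non-empty boundary, or the complement of a finite non-empty set. Then $\kappa:W_n(U)\to\Gamma_n(U)$ is $(n/2-2)$-acyclic.
\end{theorem}

\subsection{The good locus}

Fix $\epsilon$ as in Theorem \ref{thm-lef}. Let $\delta_0\le1$ be valid in Theorem \ref{thm-OG} for $K$ and in Lemma \ref{lem-reg} for $\epsilon/4$. Put
\[
\delta_1=\min(\delta_0/2,\epsilon/40),\qquad q=\lfloor\delta_1k\rfloor .
\]
For $0\le j\le q$, let $N_j\subset M_{k-j}$ be the open set of bundles $E$ which satisfy $H^0(\ad E\otimes K)=0$ and are $(\lfloor m/2\rfloor-j)$-regular. By Lemma \ref{lem-depth}, the inclusion $N_j\to M_{k-j}$ is $(q-C)$-acyclic. For $E\in N_j$, the bundle $E(m)$ is the product of a globally generated bundle and $\OO(\lceil m/2\rceil H)$, and has no $H^1$. Hence
\begin{equation}\label{eq-jets}
H^1(E(m)\otimes J)=0\quad\text{for every ideal } J\supset\prod\mathfrak m_x^{b_x}\text{ with }\sum b_x\le12q .
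\end{equation}

Call $F\in\mathcal M$ \emph{good} if $j=\operatorname{length}(F^{\vee\vee}/F)$ is at most $q$ and $F^{\vee\vee}(-m)\in N_j$.

\begin{lemma}\label{lem-good}
The good sheaves form a smooth open substack $\mathcal G\subset\mathcal M$, and the inclusion is $(q-C)$-acyclic.
\end{lemma}

\begin{proof}
The condition is constructible, so for openness we consider a family $F_t$ over a smooth curve with $F_0$ good. Let $j_t$ be the colength of $F_t$. The double dual of the family has general fibre $F_t^{\vee\vee}$. Its special fibre is a subsheaf of $F_0^{\vee\vee}$ of colength $j_0-j_t$, so its regularity exceeds that of $F_0^{\vee\vee}$ by at most $j_0-j_t$. By semicontinuity the general $F_t$ is good. Smoothness follows from $H^0(\ad F^{\vee\vee}\otimes K)=0$.

The strictly semistable sheaves have dimension at most $3k+C$ by Lemma \ref{lem-wall}. The subsheaves of colength $j$ in a given bundle form a scheme of dimension $3j$ \cite{EL}. So the stable sheaves with $j>q$ have dimension at most $4k-q+C$. The remaining sheaves which are not good have dimension at most $(4-\delta_0)k+C$. By deformation theory, a Quot scheme presenting $\mathcal M$ has depth at least $4k-C$ plus the dimension of the group. Now apply Lemma \ref{lem-depth}.
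\end{proof}

Fix a point $p\in X$. A point in the support of $z\in V_\ell$ is \emph{special} if it equals $p$ or if $\xi$ does not generate there. Write $z=z_0+z_1$, where $z_0$ is the part at the special points, and let $n(z)$ be the length of $z_0$. This function is upper semicontinuous. The possible $z_0$ of length $n$ form a closed subset of $V_n$ of dimension at most $2n$. Indeed, the punctual Hilbert scheme of length $a$ is irreducible of dimension $a-1$ \cite{Bri}. At a special point other than $p$, either $\xi$ lies in a hyperplane or the subscheme is not curvilinear.

Stratify these subsets by smooth varieties $\sigma$. We obtain a stratification of
\[
\Omega=\{z\in V_\ell:n(z)\le3q\}
\]
by submanifolds $\Sigma=\{z_0+z_1:z_0\in\sigma\}$ of codimension at least $n$. The map $\Sigma\to\sigma$ is a submersion. Its fibre over $z_0$ is $W_{\ell-n}(X\setminus S)$, where $S=\operatorname{supp}z_0\cup\{p\}$. The open stratum is $W_\ell(X\setminus p)$. Let $T\subset\Omega\cap\Phi^{-1}(0)$ be the open set where the sheaf $F$ is good.

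\begin{proposition}\label{prop-T}
The inclusion $T\to\Omega$ is $(q-C)$-acyclic.
\end{proposition}

\begin{proof}
The stack $[T/\C^*]$ is open in the vector bundle over $\mathcal G$ with fibres $H^0(F)$. Consider a section in its complement, as a section of $F^{\vee\vee}$. Either it vanishes on a curve, or its zero scheme has length more than $2q$ at the singular points of $F$ and at $p$. In both cases it vanishes on a subscheme of length $2q$ from a family of dimension at most $2q+1$. By \eqref{eq-jets}, each such subscheme imposes $4q$ conditions on $H^0(F^{\vee\vee})$. Since $H^0(F)$ has codimension at most $q$ in this space, the complement has codimension at least $q-1$ in each fibre.

With Lemma \ref{lem-good}, this shows that $[T/\C^*]\to\mathcal M$ is $(q-C)$-acyclic. By Theorem \ref{thm-lef}, the same holds for the maps from $[T/\C^*]$ to $\PP^{ss}$, to $\PP$ and to $\PP^{tf}$. Hence it holds for $T\to\Phi^{-1}(0)$. Finally, $\Phi^{-1}(0)$ and $V_\ell$ both retract to $X^{[\ell]}$, and $V_\ell\setminus\Omega$ has codimension greater than $3q$.
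\end{proof}

\subsection{The fibres of the strata}

Fix $z_0$ of length $n\le 3q$, with $S$ as above. Let $z_0'=(Z_0',\xi_0')$ be the datum associated with it in (S2), and put $j=n-\operatorname{length}Z_0'$. Let $T_{z_0}\subset W_{\ell-n}(X\setminus S)$ be the set of $z_1$ with $z_0+z_1\in T$. It is empty if $j>q$. Otherwise it consists of the $z_1$ for which $z_0'+z_1$ is the datum of a global triple $(F',s)$ with $F'(-m)\in N_j$.

\begin{lemma}\label{lem-transv}
The map $z_1\mapsto\Phi(z_0+z_1)$ is a submersion at the points of $T_{z_0}$. Hence $T$ is a submanifold of $\Omega$ transverse to all strata, and each $T\cap\Sigma\to\sigma$ is a submersion.
\end{lemma}

\begin{proof}
Suppose $g\in H^0(K\otimes L)$ annihilates the image of the differential. Vary $s=(s_1,s_2)$ near a point of $Z_1$, the subscheme of $z_1$. We get
\[
\operatorname{Res}\frac{g\,\dot s_1}{s_1^2\cdot s_2}+\operatorname{Res}\frac{g\,\dot s_2}{s_1\cdot s_2^2}=0\qquad\text{for all }\dot s .
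\]
By local duality, $g\in(s_1^2,s_2)\cap(s_1,s_2^2)=(s_1,s_2)^2$. So $g$ is a section of $I_{Z_1}^2\otimes K\otimes L$.

The second symmetric power of the Koszul sequence of $s$, twisted by $K\otimes L^{-1}$, is
\[
0\to F'^\vee\otimes K\to\ad F'\otimes K\to I^2_{Z_0'\cup Z_1}\otimes K\otimes L\to0 .
\]
Multiplication by $g$ maps $J=I_{Z_0'}^2$ to the last term. The obstruction to lifting this map lies in $\Ext^1(J,F'^\vee\otimes K)=H^1(F'\otimes J)^*$, which vanishes by \eqref{eq-jets}. A lift extends to a section of $\ad F'\otimes K$, and this section is zero by the definition of $N_j$. Hence $g=0$.
\end{proof}

\begin{lemma}\label{lem-fibre}
Let $j\le q$ and $i\le q-C$. Then $T_{z_0}\to W_{\ell-n}(X\setminus S)$ is $i$-acyclic if and only if $M_{k-j}$ has range $i$.
\end{lemma}

\begin{proof}
For $x\in S$, let $a_x$ be the length of $Z_0'$ at $x$. Choose a germ $s_0\in\OO_x^2$ with datum $z_0'$, taking $s_0=(1,0)$ if $a_x=0$. Put $J=\prod_{x\in S}\mathfrak m_x^{2a_x+1}$. A section congruent to $s_0$ modulo $J$ has the same datum at $x$, by the transformation law for residues. The stabilizer $\mathsf U$ of $s_0$ in $SL_2(\OO/J)$ is unipotent. Indeed, its value at $x$ is trivial if $a_x>0$, and fixes $(1,0)$ if $a_x=0$.

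Let $\tilde T$ be the space of triples $(F',s)$ with $F'(-m)\in N_j$ and $s$ having isolated zeros, together with a frame of determinant one modulo $J$ in which $s=s_0$. Then $\tilde T\to T_{z_0}$ is a principal $\mathsf U$-bundle, hence a homotopy equivalence.

On the other hand, \eqref{eq-jets} shows that $\tilde T$ is open in an iterated affine bundle over $N_j^S$. A section in the complement vanishes on a curve, hence on a punctual subscheme of length $2q$ away from $S$. Since $\sum(2a_x+1)+2q\le12q$, the complement has codimension at least $2q-1$. So $\tilde T\to M_{k-j}^S$ is $(q-C)$-acyclic.

Now let $b:W_{\ell-n}(X\setminus S)\to\B^S_{k-j}$ classify the topological triple of $z_0'+z_1$, twisted by $\OO(-m)$ and framed at $S$ by means of the germs $s_0$. Let $U$ be the complement of small closed balls around $S$. On $W_{\ell-n}(U)$, the map $b$ is $\kappa$ followed by the homotopy equivalence $\Gamma_{\ell-n}(U)\to\B^S_{k-j}$ which glues fixed bundles into the balls. So $b$ is $q$-acyclic by Theorem \ref{thm-scan} and Lemma \ref{lem-stab}(1).

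By the uniqueness of the topological triple, the two composites
\[
\tilde T\to W_{\ell-n}(X\setminus S)\xrightarrow{\ b\ }\B^S_{k-j}\qquad\text{and}\qquad\tilde T\to M^S_{k-j}\to\B^S_{k-j}
\]
classify the same bundle. Their frames differ by elements of the contractible group $\mathsf U$, so they are homotopic. The lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm-proj}}

Put $\delta=\delta_1/2$. Choose $C'$ so large that $\delta k-C'\geq0$ forces $k$ to be large enough for all of the above, and so that $\delta k-C'\le q-C$ for the constants in Proposition \ref{prop-T} and Lemma \ref{lem-fibre}. Suppose that some $M_k$ does not have range $\delta k-C'$. Among all such $k$, choose one with the smallest integer $i$, $0\le i\le\delta k-C'$, for which $M_k$ does not have range $i$. Since $\delta\le1$, minimality implies that $M_{k-j}$ has range $i-\max(j,1)$ for every $j\ge0$.

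Let $\Sigma$ be a stratum of $\Omega$ of codimension $c\ge1$. For $z_0\in\sigma$ we have $c\ge n\ge\max(j,1)$, so
\[
i+1-2c\le i-\max(j,1).
\]
By Lemma \ref{lem-fibre}, the map $T_{z_0}\to W_{\ell-n}(X\setminus S)$ is $(i+1-2c)$-acyclic. If $j>q$ this holds trivially, since then $i+1-2c<0$. By Lemmas \ref{lem-subm} and \ref{lem-transv}, the map $T\cap\Sigma\to\Sigma$ is $(i+1-2c)$-acyclic as well.

By Lemma \ref{lem-strata}, the relative homology of the open stratum injects into $H_*(\Omega,T)$ in degrees $\le i$. The latter vanishes in these degrees by Proposition \ref{prop-T}. Lemma \ref{lem-fibre}, applied to the empty datum $z_0$, now shows that $M_k$ has range $i$. This is a contradiction. \qed

\section{Towards the full conjecture}

We close with three questions which the present arguments do not settle.

First, the original conjecture also concerns homotopy groups. Theorem \ref{thm-main} is a statement about homology only. The arguments of Section \ref{sec-lef} are cohomological, and they determine the fundamental group of $M_k$ only after abelianization.

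Second, Theorem \ref{thm-main} is restricted to rank two, because Section \ref{sec-lef} uses that the graded pieces of an unstable sheaf are parametrized by Hilbert schemes. Theorem \ref{thm-homeo} has neither of these limitations. For the surfaces it covers, it reduces the homotopy form of the conjecture for $SU(r)$ to a statement on one projective surface, with a fixed polarization or along the ray $\alpha+nf$.

Third, one may ask about non-K\"ahler surfaces with Gauduchon metrics. On a non-K\"ahler elliptic surface the fibre class is torsion, so the proof of Lemma \ref{lem-twist} breaks down.

\appendix

\section{Proof of Theorem \ref{thm-scan}}\label{sec-app}

Up to isotopy, all open sets below are interiors of compact manifolds with corners, with no closed components. Both $W$ and $\Gamma$ take disjoint unions to products, the latter up to homotopy. The map $\kappa$ respects these decompositions, by the uniqueness of the topological triple.

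\subsection{Homological stability}

\begin{lemma}\label{lem-stab}
\begin{enumerate}
\item If $U'\subset U$ is an isotopy equivalence, then $W_n(U')\to W_n(U)$ is a homology isomorphism.
\item If $U$ is connected, the map $t:W_n(U)\to W_{n+1}(U)$ which adds a fixed reduced point near the boundary is $(n/2-1)$-acyclic.
\end{enumerate}
\end{lemma}

Here $t$ is defined on $W_n(U')$ for a slightly smaller $U'$, and we use (1).

\begin{proof}
For each $a\ge2$, stratify the variety of data of length $a$ at one point by smooth subvarieties invariant under changes of coordinates and of the frame of $L$. This stratifies $W_n(U)$ according to the non-reduced part of the datum. Each stratum is a fibre bundle over a configuration space of coloured points of $U$. So (1) holds on strata, and hence in general by Lemma \ref{lem-strata}.

A non-reduced point of length $a$ contributes at least $a-1\ge a/2$ to the codimension. So a stratum whose non-reduced part has length $e$ has real codimension at least $e$. It fibres over the space of non-reduced parts. The fibre is a configuration space of points in a connected open manifold, with labels in a $\C^*$-bundle. On fibres, $t$ is the usual stabilization map from $n-e$ to $n-e+1$ points. For labels in a bundle with connected fibres, this map is a homology isomorphism in degrees $\le(n-e)/2-1$; see \cite[Appendix B]{CP} or \cite[Theorem A.1]{KM}. Now (2) follows from Lemma \ref{lem-strata}.
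\end{proof}

Let $\bar H(U)$ be obtained from $H_*W(U)$ by inverting one map $t$ for each component of $U$. By Lemma \ref{lem-stab}, this inverts the maps $t$ at all other boundary points too. On $\Gamma(U)$ the analogous maps are homotopy equivalences. So it suffices to prove that
\begin{equation}\label{eq-goal}
\kappa:\bar H(U)\to H_*\Gamma(U)\quad\text{is an isomorphism.}
\end{equation}

\subsection{Cutting along walls}\label{subsec-walls}

Suppose that $U$ is the union of $U_-$, a collar $\Lambda\times(0,1)$, and $U_+$. The open sets $O_\tau=W(U\setminus\Lambda\times\{\tau\})$, for $0<\tau<1$, cover $W(U)$. Stacking collars makes $R=H_*W(\Lambda\times(0,1))$ an algebra, which acts on $H_*W(U_\pm)$. For $\tau_0<\dots<\tau_s$ we have
\[
H_*(O_{\tau_0}\cap\dots\cap O_{\tau_s})=H_*W(U_-)\otimes R^{\otimes s}\otimes H_*W(U_+).
\]
The first differential of the Mayer--Vietoris spectral sequence is the bar differential. Since the index set is infinite and totally ordered, the resulting complex has the homology of the bar complex \cite{Seg68}. So we obtain
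\begin{equation}\label{eq-tor}
E^2=\Tor^R\big(H_*W(U_-),H_*W(U_+)\big)\Longrightarrow H_*W(U).
\end{equation}

The sets $\Gamma(U\setminus\Lambda\times\{\tau\})$ do not cover $\Gamma(U)$, but their union is weakly equivalent to it. Indeed, vanishing somewhere on a given wall is one real condition on a section. So in a generic family with $d$ parameters, no section has a zero on each of $d+1$ given walls. Hence there is a spectral sequence \eqref{eq-tor} for $\Gamma$, and $\kappa$ induces a map between the two.

\subsection{The ball}

Let $U$ be a coordinate ball on which $L$ is trivial. Put $R=H_*W(U)$ and $R'=H_*\Gamma(U)$. These algebras are graded commutative, since two small balls can be interchanged by an isotopy. The spaces $W_n(U)$ are connected. Hence $R[t^{-1}]=\F[t^{\pm1}]\otimes R_0$ and $R'=\F[t^{\pm1}]\otimes R_0'$, where $R_0$ and $R_0'$ are connected graded algebras. We must show that $\kappa:R_0\to R_0'$ is an isomorphism.

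In $\C^2=\mathbb R^3\times\mathbb R$ consider the convex sets $Q_\tau=D^3\times[-\tau,\tau]$ for $0<\tau<1$, the sphere $A=S^2\times\{0\}$, and a point $b\in A$. Let $\mathsf P$ be the space of polynomial maps $g:\C^2\to\C^2$ with $g(b)=(1,0)$ and no zeros on $A$. Let $\mathsf C$ be the corresponding space of continuous maps.

We use the following special case of \cite[Theorem 2.13]{Aum}. Let $\mathfrak T$ be a closed real semi-algebraic subset of real dimension at most $2$ in the total space of $\OO(d)^{\oplus2}\to\mathbb P^2$. Then the holomorphic sections avoiding $\mathfrak T$ have the same homology as the continuous ones, in degrees less than $d$. Take for $\mathfrak T$ the zero vectors over $A$, and let $d\to\infty$. The value $g(b)$ splits off as a factor $\C^2\setminus0$ on both sides. So $\mathsf P\to\mathsf C$ is a homology isomorphism.

In both spaces let $O_\tau$ be the open set of maps with no zeros on $\partial Q_\tau$. As in Section \ref{subsec-walls}, their union is weakly equivalent to the whole space. Fix $\tau_0<\dots<\tau_s$, put $Q=Q_{\tau_s}$, and let $U'=Q\setminus\bigcup\partial Q_{\tau_i}$. We claim that taking zero data gives a weak equivalence from $O_{\tau_0}\cap\dots\cap O_{\tau_s}\subset\mathsf P$ to $W(U')$.

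By Runge approximation we may replace polynomials by maps holomorphic near $Q$. A family of such maps amounts to a family of zero data together with two further choices. The first is a holomorphic triple near $Q$, which by (S1) is unique up to the contractible group $\OO(Q)$. The second is a trivialization of its bundle, of determinant one, sending $s(b)$ to $(1,0)$. This is unique up to the group of $\theta\in SL_2(\OO(Q))$ such that $\theta(b)$ fixes $(1,0)$, and that group is contractible by dilation towards $b$. Both choices can be made locally in the parameter, by Grauert's Oka principle. So they can be made over a disk of parameters, extending a given choice on its boundary. This proves the claim. In the same way, the corresponding subset of $\mathsf C$ is weakly equivalent to $\Gamma(U')$.

The region between two consecutive $\partial Q_{\tau_i}$ consists of two balls. So the Mayer--Vietoris spectral sequence of $\mathsf P$ has
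\[
E^2=\Tor^{R\otimes R}(R,\F)=\Tor^R(\F,\F)=\Lambda[e]\otimes\Tor^{R_0}(\F,\F).
\]
Here $t$ acts on $\F$ as $1$, and $\Lambda[e]$ is an exterior algebra on a class of bidegree $(1,0)$. The same holds for $\mathsf C$, with $R_0'$ in place of $R_0$.

Filter the mapping cone so that its $E^1$ page is the cone of the two $E^1$ pages. This spectral sequence converges to zero. Let $d\ge1$ be the least degree in which $\kappa_d:(R_0)_d\to(R_0')_d$ is not bijective. The $E^2$ page of the cone vanishes in all rows below $d$, and in the column $0$. In row $d$, the reduced bar complexes of $R_0$ and $R_0'$ differ only in the terms of length one. So $E^2_{1,d}=\operatorname{coker}\kappa_d$, and $E^2_{2,d}$ contains $\ker\kappa_d$. No non-zero differential can enter or leave these two positions. Hence $\kappa_d$ is bijective, a contradiction. This proves \eqref{eq-goal} for balls.

\subsection{Attaching handles}

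By the K\"unneth formula we may assume $U$ is connected. It has a handle decomposition with one $0$-handle and no $4$-handle. We argue by induction on the largest index $i$ and on the number of handles of that index.

Let $U_+$ be a handle of index $i$, attached to a connected $U_-$ along $\Lambda=S^{i-1}\times D^{4-i}$. By induction, \eqref{eq-goal} holds for $U_-$, for $U_+$ and for $\Lambda\times(0,1)$. Each component of $\Lambda$ has non-empty boundary. So the class of a point near this boundary is central in $R$, and it acts on $H_*W(U_\pm)$ as a map $t$. Let $\bar R$ be the localization of $R$ at these classes.

Now invert, in \eqref{eq-tor}, the map $t$ at a boundary point of $U$ which lies in $U_-$. Since localization is flat, we get
\[
E^2=\Tor^{\bar R}\big(\bar H(U_-),\bar H(U_+)\big)\Longrightarrow\bar H(U).
\]
The map $\kappa$ is an isomorphism from this $E^2$ page to the one for $\Gamma$. This proves \eqref{eq-goal}, and with it Theorem \ref{thm-scan}. \qed

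\end{document}
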